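\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\calC}{\mathscr C}
\newcommand{\calD}{\mathscr D}
\newcommand{\F}{\mathscr F}
\newcommand{\calY}{\mathscr Y}
\newcommand{\calV}{\mathscr V}
\newcommand{\K}{\mathsf K}
\newcommand{\G}{\mathsf G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
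\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\begin{center}
{\huge Singular L\'evy SDEs in the full subcritical regime\\[2mm] and a phase transition for the Brox diffusion}
\vspace{8mm}
\hrule
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We prove that SDEs with enhanced distributional drift and non-degenerate symmetric $\alpha$-stable noise, $\alpha\in(1,2]$, have a unique martingale solution for every drift regularity $\beta>1-\alpha$. The previous threshold was $(2-2\alpha)/3$, and we show that the new one is optimal. The enhancement consists of finitely many Taylor coefficients of the mean displacement, and we construct it for a class of Gaussian drifts. As an application we treat the Brox diffusion with L\'evy noise on the real line for all $\alpha\in(1,2]$. For $\alpha>3/2$ its smooth approximations converge to a non-trivial strong Markov process. For $\alpha\le 3/2$, including the critical value, they converge to the driving noise.
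\vspace{5mm}
\hrule

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq:sde}
dX_t=V(t,X_t)dt+dL_t,\qquad X_0=x\in\R^d,
\end{equation}
with a symmetric $\alpha$-stable process $L$, $\alpha\in(1,2]$, and a drift $V\in C([0,T],\calC^\beta)$ of negative H\"older--Besov regularity. At a small length scale $\ell$, the strength of the drift relative to the noise is $\ell^{\alpha+\beta-1}$. So the equation is subcritical exactly if $\beta>1-\alpha$.

For general drifts, only part of this range has been covered. The Young regime $\beta>(1-\alpha)/2$ is treated in \cite{ABM,LZ,CM}. Below it, the distribution $V$ alone does not determine the law of a weak solution \cite{KP2}, and it has to be enhanced by further data. For Brownian noise, Delarue and Diel \cite{DD} and Cannizzaro and Chouk \cite{CC} reached $\beta>-2/3$ with one additional term. Kremp and Perkowski \cite{KP} extended this to stable noise and $\beta>(2-2\alpha)/3$. Rougher drifts have been treated under structural assumptions, in particular for Brownian noise and divergence-free $V$ \cite{GP,HZ,CHZ}. It is suggested in \cite{KP} that higher order expansions, for instance via regularity structures \cite{Hai}, should lead further. We are not aware of a work that carries this out for \eqref{eq:sde}.

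Our main result, Theorem~\ref{thm:main}, extends \cite[Theorem~4.2]{KP} to all $\beta>1-\alpha$, in every dimension and for every non-degenerate spectral measure. We expand the mean displacement $\E[X_t-X_s\,|\,X_s=x]$ in powers of $V$ and take the first
\[
N=\Big\lfloor\frac{\alpha-1}{\alpha+\beta-1}\Big\rfloor
\]
terms as the enhancement. The Young regime is $N=1$, and the paracontrolled regime of \cite{KP} is $N=2$. At $\beta=1-\alpha$ no finite number of terms suffices (Proposition~\ref{prop:sharp}).

The proof uses neither paraproducts nor regularity structures. It compares the transition operators at two time scales and shows that only their action on linear functions can grow. This is a renormalization group argument in the spirit of \cite{BK,Duc}. Its conclusion resembles Lyons' extension theorem \cite{Lyo}; see also \cite{GT} for operator-valued iterated integrals. To enhance Gaussian drifts we use the spectral gap inequality inductively, an idea that we take from \cite{LOTT,HS}; see also \cite{ChM}.

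Our application is the Brox diffusion \cite{Bro} with L\'evy noise, where $d=1$ and $V$ is a white noise in space. It was constructed in \cite{KP} for periodic noise and $\alpha>7/4$. The authors expected that $\alpha>3/2$ suffices and that periodicity is not needed, and we prove both. The value $3/2$ is critical, as was already seen in Fogedby's non-rigorous renormalization group analysis \cite{Fog}. For $\alpha\le3/2$ no expansion in $V$ is available. We show that in this case the drift disappears in the limit, whatever its intensity (Theorem~\ref{thm:brox}). The key is a deterministic estimate, Proposition~\ref{prop:mobility}. It implies that the arctangent of the effective velocity is a globally Lipschitz function of a periodic drift in $L^2$.

\paragraph{Structure of the paper}
Section~\ref{s:pre} introduces the operator norms and the two-scale estimate. Section~\ref{s:pde} treats the Kolmogorov backward equation, and Section~\ref{s:mp} contains the main theorem and its optimality. Gaussian drifts are enhanced in Section~\ref{s:gauss}, and Section~\ref{s:brox} is devoted to the Brox diffusion. Two computations are deferred to the appendix.

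\section{Preliminaries}\label{s:pre}

We fix $T>0$ and $\alpha\in(1,2]$. As in \cite{KP}, $\calC^\gamma$ is the closure of $C_b^\infty$ in $B^\gamma_{\infty,\infty}$, and $C_TE=C([0,T],E)$. A \emph{smooth drift} is an element of $C_TC_b^\infty(\R^d,\R^d)$. We assume throughout that
\[
\E[e^{iz\cdot L_t}]=\exp\Big(-t\int_{|e|=1}|z\cdot e|^\alpha\,\nu(de)\Big)
\]
for a finite symmetric measure $\nu$ whose support spans $\R^d$. The process $L$ has generator $-\mathscr L$, semigroup $(P_t)$ and densities $(p_t)$. To a time interval $I=[s,t]$ we attach the length scale $\ell_I=(t-s)^{1/\alpha}$. We use the submultiplicative weights $w_\ell(y)=1+|y|/\ell$.

\begin{lemma}\label{lem:heat}
Let $k\in\{0,1,2\}$ and $0<h\le\ell^\alpha$. Then $\int|\nabla^kp_h|w_\ell\lesssim h^{-k/\alpha}$. In particular, $|g|\le w_\ell(\cdot-x)$ implies $|\nabla^kP_hg|\lesssim h^{-k/\alpha}w_\ell(\cdot-x)$.
\end{lemma}

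\begin{proof}
By scaling and monotonicity in $\ell$ we may take $h=\ell=1$. The case $\alpha=2$ is clear. Otherwise, split $L_1$ according to jumps of size at most one and larger than one. The characteristic exponent of the first part is smooth, has polynomially bounded derivatives and is at least $c|z|^\alpha-C$. So this part has a Schwartz density. The second part is independent of it and has a finite first moment.
\end{proof}

Let $\calD$ be the space of $C^1$ functions with bounded gradient. By an \emph{operator} we mean a linear map $R:\calD\to C_b^1$ that vanishes on constants. It acts componentwise on vector fields such as $\id(x)=x$. We set
\[
\|R\|_\ell=\sup\big\{\ell^{-1}|Rf(x)|+|\nabla Rf(x)|:\ x\in\R^d,\ f\in\calD,\ |\nabla f|\le w_\ell(\cdot-x)\big\}.
\]
Let $\Lambda\ge\ell$. Since $w_\Lambda(z-x)\le w_\Lambda(y-x)w_\ell(z-y)$, we have
\begin{equation}\label{eq:weight}
|\nabla f|\le w_\Lambda(\cdot-x)\quad\Longrightarrow\quad \ell^{-1}|Rf|+|\nabla Rf|\le\|R\|_\ell\,w_\Lambda(\cdot-x).
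\end{equation}
Together with Lemma~\ref{lem:heat} this gives, for $0\le h\le\ell^\alpha$,
\begin{equation}\label{eq:algebra}
\|R\|_\Lambda\le\|R\|_\ell,\qquad\|RR'\|_\ell\le\|R\|_\ell\|R'\|_\ell,\qquad\|P_hR\|_\ell+\|RP_h\|_\ell\lesssim\|R\|_\ell.
\end{equation}

\begin{lemma}[Two-scale estimate]\label{lem:twoscale}
Let $h=\ell^\alpha$, let $M\ge2$ be an integer and $\Lambda=M^{1/\alpha}\ell$. If $\|R_i\|_\ell\le r$ and $\|R_i\id\|_\infty\le\ell a$ for $0\le i<M$, then
\[
\Big\|\sum_{i=0}^{M-1}P_{ih}R_iP_{(M-1-i)h}\Big\|_\Lambda\le C\big(r+M^{1-1/\alpha}a\big),
\]
where $C$ does not depend on $M$ or $\ell$.
\end{lemma}

\begin{proof}
The term $i=0$ is $\lesssim r$ by \eqref{eq:algebra}. Let $i\ge1$, let $|\nabla f|\le w:=w_\Lambda(\cdot-x)$ and $g=P_{(M-1-i)h}f$. Then $|\nabla g|\lesssim w$. Moreover,
\[
|\nabla g(z)-\nabla g(y)|\lesssim(M-i)^{-1/\alpha}w(y)w_\ell(z-y).
\]
For $i=M-1$ this follows from the gradient bound. The same is true for $|z-y|>\Lambda$, where the left hand side is $\lesssim w(y)|z-y|/\Lambda$. In the remaining case we use $|\nabla^2g|\lesssim(M-i)^{-1/\alpha}\ell^{-1}w$.

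For fixed $y$ let $g_y(z)=g(z)-\nabla g(y)\cdot z$. Then
\[
|R_ig(y)|=|R_i\id(y)\cdot\nabla g(y)+R_ig_y(y)|\lesssim\ell\big(a+r(M-i)^{-1/\alpha}\big)w(y),
\]
and Lemma~\ref{lem:heat} yields
\[
\Lambda^{-1}|P_{ih}R_ig(x)|+|\nabla P_{ih}R_ig(x)|\lesssim i^{-1/\alpha}\big(a+r(M-i)^{-1/\alpha}\big).
\]
The sum over $1\le i<M$ is $\lesssim M^{1-1/\alpha}a+M^{1-2/\alpha}r$, and $\alpha\le2$.
\end{proof}

\section{The Kolmogorov backward equation}\label{s:pde}

We want to solve
\begin{equation}\label{eq:kolm}
\mathscr G^Vu:=(\partial_t-\mathscr L+V\cdot\nabla)u=f,\qquad u(T,\cdot)=u^T.
\end{equation}
Let first $V$ be smooth, and let $Q_{s,t}$ be the transition kernels of \eqref{eq:sde}. Then the mild solution is
\begin{equation}\label{eq:u}
u_s=Q_{s,T}u^T-\int_s^TQ_{s,r}f_r\,dr.
\end{equation}
Picard iteration gives the Dyson series $Q_{s,t}=\sum_{n\ge0}R^n_{s,t}$ on $\calD$, where
\[
R^0_{s,t}=P_{t-s},\qquad R^n_{s,t}g=\int_s^tP_{r-s}(V_r\cdot\nabla R^{n-1}_{r,t}g)\,dr.
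\]
It converges for every smooth $V$, since the Volterra kernel $(r-s)^{-1/\alpha}$ is integrable. We also write $R^n_I(V)$ for $I=[s,t]$. Splitting the domain of integration gives Chen's relation
\begin{equation}\label{eq:chen}
R^n_{s,t}=\sum_{k=0}^nR^k_{s,r}R^{n-k}_{r,t},\qquad s\le r\le t.
\end{equation}
By Lemma~\ref{lem:heat}, \eqref{eq:weight} and induction, we have with a constant independent of $T$
\begin{equation}\label{eq:apriori}
\|R^n_I\|_{\ell_I}\le(C\|V\|_\infty\ell_I^{\alpha-1})^n,\qquad n\ge1.
\end{equation}
Let $m^n_I=R^n_I\id$. Thus $m^0_I=\id$ and $m^1_{s,t}=\int_s^tP_{r-s}V_rdr$, and $m_I=\sum_{n\ge1}m_I^n$ is the mean displacement during $I$. Lemma~\ref{lem:twoscale} suggests that these functions are the only data that we need.

\begin{definition}[Enhanced drift]\label{def:enh}
Let $\beta\in(1-\alpha,0)$, $\delta=\alpha+\beta-1$ and $N=\lfloor(\alpha-1)/\delta\rfloor$. Set
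\[
[m^n]_n=\sup_{I\subset[0,T]}\ell_I^{-1-n\delta}\|m^n_I\|_\infty.
\]
The space $\calY^\beta$ is the closure of $\{(m^1(V),\dots,m^N(V)):V\text{ smooth}\}$ for the norm $\max_{n\le N}[m^n]_n$. For $\calV=(m^1,\dots,m^N)\in\calY^\beta$ we write $\tn\calV=\max_{n\le N}[m^n]_n^{1/n}$. We call $\calV$ an enhancement of $V\in C_T\calC^\beta$ if $m^1_{s,t}=\int_s^tP_{r-s}V_rdr$. A smooth drift is identified with $(m^1(V),\dots,m^N(V))$.
\end{definition}

The next lemma shows that this notion contains the one of \cite{KP}. We prove it in Appendix~\ref{a:comp}.

\begin{lemma}\label{lem:comp}
Let $\beta\in(\frac{2-2\alpha}3,0)$. Smooth drifts that converge in the space $\mathscr X^\beta$ of \cite[Definition~3.5]{KP} converge in $\calY^{\beta'}$, for every $\beta'<\beta$ close enough to $\beta$.
\end{lemma}

For smooth $V,W$ and $n\ge1$ we define
\begin{gather*}
x_n(V,W)=\sup_I\ell_I^{-n\delta}\|R_I^n(V)-R_I^n(W)\|_{\ell_I},\qquad x_n(V)=x_n(V,0),\\
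Y_n(V,W)=\Big(1+\max_{k\le n}\big(x_k(V)+x_k(W)\big)\Big)^n\max_{k\le n}x_k(V,W),\qquad Y_0=0.
\end{gather*}
These quantities are finite by \eqref{eq:apriori}. In Section~\ref{s:gauss} it will be useful to test the enhancement at countably many points only. A \emph{$\theta$-grid} assigns to every dyadic subinterval $I$ of $[0,T]$ a set $\Gamma_I$ that is $\theta\ell_I$-dense in $\R^d$. Given such a grid, let
\[
H_n(V,W)=\sup_{I\text{ dyadic}}\ \sup_{x\in\Gamma_I}\ell_I^{-1-n\delta}|m_I^n(V)(x)-m^n_I(W)(x)|.
\]

\begin{proposition}\label{prop:ext}
There are $C_0,\theta>0$ such that for all smooth $V,W$, all $n\ge1$ and every $\theta$-grid,
\begin{align}
x_n(V)&\le(C_0\tn V)^n,\label{eq:ext1}\\
x_n(V,W)&\lesssim_n\mathbf 1_{n\le N}H_n(V,W)+Y_{n-1}(V,W).\label{eq:ext2}
\end{align}
\end{proposition}

\begin{proof}
Divide $I$ into $M$ consecutive intervals $I_0,\dots,I_{M-1}$ of equal length. By \eqref{eq:chen},
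\begin{equation}\label{eq:split}
R^n_I=\sum_{n_0+\dots+n_{M-1}=n}R^{n_0}_{I_0}\cdots R^{n_{M-1}}_{I_{M-1}}.
\end{equation}
The terms with exactly one non-zero index form a sum as in Lemma~\ref{lem:twoscale}. We bound all other terms by \eqref{eq:algebra}. With $x_n=x_n(V)$, taking the supremum over $I$ gives
\begin{equation}\label{eq:rec}
M^{n\delta/\alpha}x_n\le C\big(x_n+M^{1-1/\alpha}[m^n]_n\big)+C_My_n,\qquad y_n=\sum_{k\ge2}\ \sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}x_{n_1}\cdots x_{n_k}.
\end{equation}
Here $C$ is independent of $M$, and both constants are independent of $n$. Since $(N+1)\delta>\alpha-1$, we can fix a power of two $M$ with
\[
M^{\delta/\alpha}\ge4C,\qquad M^{(N+1)\delta/\alpha}\ge4C(1+dM^{1-1/\alpha}).
\]
Let $K>\tn V$. We use $[m^n]_n\le K^n$ for $n\le N$ and $[m^n]_n\le dx_n$ for $n>N$. As $x_n<\infty$, we can absorb $x_n$ and obtain $x_n\le C'(K^n+y_n)$ for all $n$, with some $C'\ge1$. Put $c=(4C')^{-2}$ and $S_n=\sum_{k=1}^nx_k(c/K)^k$. Then $S_n\le C'(2c+\sum_{k\ge2}S_{n-1}^k)$, so $S_n\le1/(4C')$ by induction. This proves \eqref{eq:ext1}.

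For \eqref{eq:ext2}, let $\tilde x_n$ be defined as $x_n(V,W)$, but with the supremum over dyadic intervals only. By the mean value theorem, for dyadic $I$,
\[
\ell_I^{-1-n\delta}\|m^n_I(V)-m_I^n(W)\|_\infty\le\min\{H_n(V,W)+d\theta\tilde x_n,\ d\tilde x_n\}.
\]
Subtract the identities \eqref{eq:split} for $V$ and $W$, and telescope the products with at least two non-zero indices. We get \eqref{eq:rec} for $\tilde x_n$, with this minimum in place of $[m^n]_n$ and a multiple of $Y_{n-1}(V,W)$ in place of $y_n$. If $d\theta M^{1-1/\alpha}\le1$, we can again absorb $\tilde x_n$. This gives \eqref{eq:ext2} for $\tilde x_n$.

An interval $I$ with dyadic endpoints is a finite union of consecutive dyadic intervals $I'$, with at most two of each length. So $\sum_{I'}\ell_{I'}^{k\delta}\lesssim\ell_I^{k\delta}$ for $k\ge1$. Expand $R^n_I$ along this partition. Each term has at most $n$ factors $R^k_{I'}$ with $k\ge1$, separated by free semigroups. Hence \eqref{eq:algebra} gives
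\[
\|R^n_I(V)-R^n_I(W)\|_{\ell_I}\lesssim_n\ell_I^{n\delta}(\tilde x_n+Y_{n-1}(V,W)).
\]
General intervals follow by continuity of $R^n_{s,t}g(x)$ and $\nabla R^n_{s,t}g(x)$ in $(s,t)$.
\end{proof}

For $K>0$ we set $h_K=T\wedge(2C_0K)^{-\alpha/\delta}$. If $\tn V\le K$ and $|I|\le h_K$, then $\|R^n_I\|_{\ell_I}\le2^{-n}$ and
\begin{equation}\label{eq:m}
\|m_I\|_\infty\lesssim K\ell_I^{1+\delta},\qquad\|m_I-m^1_I\|_\infty\lesssim K^2\ell_I^{1+2\delta}.
\end{equation}

\begin{theorem}\label{thm:pde}
Let $\beta\in(1-\alpha,0)$ and $\calV\in\calY^\beta$. There is a unique family of Markov kernels $Q_{s,t}$ such that for all smooth $V^k\to\calV$ in $\calY^\beta$, with transition kernels $Q^k$,
\[
\sup_{s\le t}\ \sup_{g\in\calD,\ \|\nabla g\|_\infty\le1}\|Q^k_{s,t}g-Q_{s,t}g\|_{C_b^1}\longrightarrow0.
\]
It satisfies the Chapman--Kolmogorov equation, and $Q_{s,t}g(x)$ is continuous in $(s,t,x)$ for bounded uniformly continuous $g$. For $f\in C_T\calC^\eps$, $\eps>0$, and $u^T\in\calC^3$, the solutions of \eqref{eq:kolm} with drift $V^k$ converge uniformly to the function $u$ in \eqref{eq:u}.
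\end{theorem}

\begin{proof}
Let $K>\sup_k\tn{V^k}$. By \eqref{eq:ext1}, \eqref{eq:ext2} and induction, $x_n(V^k,V^l)\to0$ as $k,l\to\infty$, for every $n$. For $t-s\le h_K$ the terms $n\ge1$ of the Dyson series are bounded by $2^{-n}$. So on such intervals $(Q^k)$ is Cauchy in the stated sense, and $\|\nabla Q^k_{s,t}g\|_\infty\le2\|\nabla g\|_\infty$. Composing at most $\lceil T/h_K\rceil$ kernels gives the Cauchy property for all $s\le t$. In particular, the measures $Q^k_{s,t}(x,\cdot)$ converge in the $1$-Wasserstein distance, uniformly in $(s,t,x)$. Hence $Q^k_{s,t}g$ converges uniformly also for bounded uniformly continuous $g$, and the remaining properties pass to the limit. Interlacing two sequences shows that the limit depends only on $\calV$.
\end{proof}

We call $u$ the solution of $\mathscr G^{\calV}u=f$, $u(T,\cdot)=u^T$. The solutions in \cite[Section~3]{KP} are limits of classical solutions as well, so by Lemma~\ref{lem:comp} they agree with ours.

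\begin{remark}
The limits $R^n$ of the Dyson terms can be described without approximation. They form the only family of operators that satisfies \eqref{eq:chen} with $R^0_{s,t}=P_{t-s}$, has $x_n<\infty$ for all $n$, and has $R^n\id=m^n$ for $n\le N$. To see this, apply the argument for \eqref{eq:rec} to the difference of two such families, at the first level where they differ.
\end{remark}

\section{Well-posedness of the martingale problem}\label{s:mp}

Let $X$ be the canonical process on $D([0,T],\R^d)$ and $(\F_t)$ its filtration. We use the solution concept of \cite{DD,CC,KP}.

\begin{definition}[Martingale problem]
Let $\calV\in\calY^\beta$. A probability measure on $D([0,T],\R^d)$ solves the martingale problem for $(\mathscr G^\calV,\delta_x)$ if $X_0=x$ almost surely and
\[
u(t,X_t)-u(0,x)-\int_0^tf(s,X_s)ds,\qquad t\in[0,T],
\]
is a martingale whenever $f\in C_T\calC^\eps$ with $\eps>0$, $u^T\in\calC^3$, and $u$ solves $\mathscr G^\calV u=f$, $u(T,\cdot)=u^T$.
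\end{definition}

\begin{theorem}\label{thm:main}
Let $\alpha\in(1,2]$, $\beta\in(1-\alpha,0)$ and $\calV\in\calY^\beta$. For every $x\in\R^d$ the martingale problem for $(\mathscr G^\calV,\delta_x)$ has exactly one solution, and under it $X$ is a strong Markov process. For all smooth $V^k\to\calV$ in $\calY^\beta$, the solutions of \eqref{eq:sde} with drift $V^k$ converge to it in law.
\end{theorem}

We first bound the drift term. The argument is that of the stochastic sewing lemma \cite{Le}.

\begin{lemma}\label{lem:drift}
Let $V$ be smooth with $\tn V\le K$, let $X$ solve \eqref{eq:sde}, and let $Z_t=\int_0^tV(r,X_r)dr$. Then for $p\in[2,\infty)$ and $t-s\le h_K$,
\[
\Big\|\sup_{r\in[s,t]}|Z_r-Z_s|\Big\|_{L^p}\lesssim_pK(t-s)^{(1+\delta)/\alpha},\qquad\Big\|\sup_{r\le T}|Z_r|\Big\|_{L^p}\lesssim_p(1+K)^{\alpha/\delta}.
\]
\end{lemma}

\begin{proof}
Let $(t_i)$ divide $[s,t]$ into $2^j$ equal parts, and set
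\[
Z^{(j)}=\sum_i\E[Z_{t_{i+1}}-Z_{t_i}|\F_{t_i}]=\sum_im_{t_i,t_{i+1}}(X_{t_i}).
\]
Then $Z_t-Z_s-Z^{(j)}$ is a sum of $2^j$ martingale differences of size $O(2^{-j}\|V\|_\infty)$, so it tends to zero in $L^2$. Also $Z^{(j+1)}-Z^{(j)}$ is a sum of $2^j$ martingale differences, and by \eqref{eq:m} each is $\lesssim K(2^{-j}(t-s))^{(1+\delta)/\alpha}$. Since $(1+\delta)/\alpha>1/2$, Burkholder's inequality and summation over $j$ give $\|Z_t-Z_s\|_{L^p}\lesssim K(t-s)^{(1+\delta)/\alpha}$. Kolmogorov's criterion yields the first bound. The second follows by covering $[0,T]$ with $\lceil T/h_K\rceil$ intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: Convergence.} Let $X^k=x+Z^k+L$ be the solution with drift $V^k$. By Lemma~\ref{lem:drift}, $(Z^k)$ is tight in $C([0,T],\R^d)$. So $(X^k)$ is tight in $D([0,T],\R^d)$, and its limit points have no fixed times of discontinuity. By Theorem~\ref{thm:pde}, the finite-dimensional distributions converge to those of a Markov process with kernels $Q_{s,t}$. Hence $X^k$ converges in law to this process. It has the strong Markov property, because its paths are right-continuous and $Q_{s,t}g(x)$ is jointly continuous for $g\in C_b^\infty$.

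\textit{Step 2: Existence.} Under the limit law, \eqref{eq:u} and the Markov property give
\[
u(t,X_t)-\int_0^tf(r,X_r)dr=\E\Big[u^T(X_T)-\int_0^Tf(r,X_r)dr\,\Big|\,\F_t\Big].
\]

\textit{Step 3: Uniqueness.} Consider any solution. Take $u^T=0$ and $f(r,y)=h(r)g(y)$, with $h$ continuous and $g\in C_b^\infty$. The martingale property gives, for $E\in\F_s$,
\[
\int_s^Th(r)\E[\mathbf 1_Eg(X_r)]dr=\int_s^Th(r)\E[\mathbf 1_EQ_{s,r}g(X_s)]dr.
\]
By right-continuity, $\E[g(X_r)|\F_s]=Q_{s,r}g(X_s)$ for $s\le r<T$. For $r=T$ we take $f=0$ and $u^T=g$. So the finite-dimensional distributions are determined.
\end{proof}

Next we show that the range of $\beta$ cannot be enlarged. At $\beta=1-\alpha$ we have $\delta=0$, and then no finite number of the functions $m^n$ determines the limit. For smaller $\beta$ the corresponding norms are weaker, so the same example applies.

\begin{proposition}\label{prop:sharp}
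Let $\alpha\in(1,2]$ and $N\in\N$. There are smooth drifts $V^k\to0$ in $C_T\calC^{1-\alpha}$ with $\sup_I\ell_I^{-1}\|m_I^n(V^k)\|_\infty\to0$ for $1\le n\le N$, such that $X^k_t-x-L_t\to te_1$ in $L^2$ for every $t\in[0,T]$.
\end{proposition}

\begin{proof}
We use drifts that point along $e_1$ and depend only on $(t,x_1)$, so we may take $d=1$. Consider the pulse $W(t,x)=\gamma(t)\cos(x-t)$, where $\gamma\in C_c^\infty(0,1)$ is non-negative and not zero. The spatial mean $D(\lambda)=\sum_{n\ge1}D_n\lambda^n$ of $m_{0,1}(\lambda W)$ is entire in $\lambda$. It satisfies $|D(\lambda)|\lesssim|\lambda|$ on $\R$, while
\[
D_2=\frac12\iint_{r<r'}\gamma(r)\gamma(r')e^{-c(r'-r)}\sin(r'-r)\,dr\,dr'>0.
\]
So $D$ is not a polynomial, and there is $n_0>N$ with $D_{n_0}\ne0$. The reflected pulse $-W(t,-x)$ has the coefficients $-D_n$.

For small $\lambda>0$, divide time into slots of length $1/\lambda$ and place one pulse in the last unit of time of each slot. A cycle consists of $\binom{n_0}j$ pulses $j\lambda W$ for each $j=1,\dots,n_0$, reflected if $n_0-j$ is odd. Let $U$ be the periodic repetition of this cycle. The sum $\sum_j(-1)^{n_0-j}\binom{n_0}jj^n$ vanishes for $1\le n<n_0$ and equals $n_0!$ for $n=n_0$. So the means of order $n<n_0$ cancel over a cycle, and the velocity
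\[
v=\frac{\lambda}{2^{n_0}-1}\sum_j(-1)^{n_0-j}\binom{n_0}jD(j\lambda)
\]
satisfies $|v|\simeq\lambda^{n_0+1}$. Reflecting $U$ if necessary, we may assume $v>0$.

Let $(t_i)$ be the partition of $[s,t]$ induced by the slots. By \eqref{eq:chen},
\[
m^n_{s,t}=\sum_i\sum_{k<n}R^k_{s,t_i}m^{n-k}_{t_i,t_{i+1}},\qquad m_{s,t}=\sum_iQ_{s,t_i}m_{t_i,t_{i+1}}.
\]
Every slot begins with a free evolution of duration $1/\lambda-1$. So, except on the first interval, $m^{n-k}_{t_i,t_{i+1}}$ and $m_{t_i,t_{i+1}}$ differ from their spatial means by $O(e^{-c/\lambda})$ in $C_b^1$. For $k\ge1$ the operator $R^k$ kills constants and obeys \eqref{eq:apriori}. Incomplete cycles contribute $O(\lambda)$. Therefore, as long as $t$ is at most a fixed power of $1/\lambda$,
\[
\|m^n_{s,t}(U)\|_\infty\lesssim\lambda\min\{1,t-s\}\quad(1\le n\le N),\qquad\|m_{s,t}(U)-v(t-s)\|_\infty\lesssim\lambda.
\]
The drift term $Z$ of the equation with drift $U$ thus satisfies
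\[
\E|Z_t-vt|^2=2\E\int_0^t(U(r,X_r)-v)\big(m_{r,t}(X_r)-v(t-r)\big)dr\lesssim\lambda^2t.
\]
Now let $\eps^{\alpha-1}=v$ and $V(t,x)=\eps^{1-\alpha}U(\eps^{-\alpha}t,x/\eps)$. This drift has the single spatial frequency $1/\eps$, so $\|V\|_{C_T\calC^{1-\alpha}}\lesssim\lambda$. By scaling, $\|m^n_I(V)\|_\infty\lesssim\lambda\ell_I$ for $n\le N$, and $\E|X_t-x-L_t-t|^2\lesssim\eps^{2-\alpha}\lambda^2$. It remains to send $\lambda\to0$.
\end{proof}

\section{Gaussian drifts}\label{s:gauss}

Let $\T^d_\Theta=\R^d/\Theta\mathbb Z^d$ with $\Theta\ge1$. We identify distributions on $\T^d_\Theta$ with periodic distributions on $\R^d$, and $\|\cdot\|_q$ denotes the norm of $L^q(\T^d_\Theta)$. Let $\eta$ be a smooth probability density supported in the unit ball, and $\eta_\eps=\eps^{-d}\eta(\cdot/\eps)$ for $\eps\in(0,1]$.

\begin{theorem}\label{thm:gauss}
Let $V$ be a centered, stationary, $\R^d$-valued Gaussian distribution on $\T^d_\Theta$ with the same law as $V(-\,\cdot)$. Assume that its Cameron--Martin norm satisfies $\|h\|_q\le\sigma\|h\|_{\mathscr H}$ for some $q\in(\frac d{\alpha-1},\infty)$, and let $\beta\in(1-\alpha,-d/q)$. Then for every $p<\infty$ the drifts $V_\eps=\eta_\eps*V$ converge in $L^p(\Omega;\calY^\beta)$ to an enhancement of $V$ that does not depend on $\eta$. For every $\kappa>0$,
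\begin{equation}\label{eq:growth}
\sup_\eps\E[\tn{V_\eps}^p]^{1/p}\le C\Theta^\kappa,
\end{equation}
where $C$ is independent of $\Theta$ and depends on $V$ only through $\sigma$ and $q$.
\end{theorem}

For white noise in $d=1$ we can take $q=2$ as soon as $\alpha>3/2$. For $d\ge2$ and any $\beta_0\in(1-\alpha,0)$, the Sobolev embedding shows that the theorem applies with $q=d/|\beta_0|$ to the field with $\mathscr H=H^{d/2+\beta_0}$. This field has regularity just below $\beta_0$. So Theorem~\ref{thm:main} has natural examples throughout the subcritical regime.

\begin{lemma}\label{lem:Lq}
Let $q\in(d,\infty)$, and let $V,W$ and $f$ be smooth and $\Theta$-periodic. Uniformly in $\Theta\ge1$ we have $\|R^0_If\|_\infty\lesssim\ell_I^{-d/q}\|f\|_q$ and, for $n\ge1$,
\[
\|(R^n_I(V)-R^n_I(W))f\|_\infty\lesssim_n\ell_I^{n\delta-d/q}\,Y_n(V,W)\|f\|_q.
\]
\end{lemma}

\begin{proof}
Let $h=\ell^\alpha\le T$, and let $g$ be $P_hf$ or $\ell\nabla P_hf$. Then $\|g\|_q+\ell\|\nabla g\|_q\lesssim\|f\|_q$. Set $g^*(x)=\sup_y|g(y)|/w_\ell(y-x)$. Morrey's inequality on balls of radius $\ell$ gives
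\[
g^*(x)^q\lesssim\ell^{-d}\int_{\R^d}w_\ell(y-x)^{-q}\big(|g|^q+\ell^q|\nabla g|^q\big)(y)\,dy.
\]
As $q>d$, we get $\|g^*\|_q+\ell^{d/q}\|g^*\|_\infty\lesssim\|f\|_q$. This proves the bound for $R^0$. For any operator $R$ we have $|RP_hf|\le\|R\|_\ell(\ell\nabla P_hf)^*$, and hence
\begin{equation}\label{eq:RP}
\|RP_hf\|_q+\ell^{d/q}\|RP_hf\|_\infty\lesssim\|R\|_\ell\|f\|_q.
\end{equation}
Let $I=[s,t]$ and $t_j=t-2^{-j}(t-s)$. Telescoping $R^n_{s,t_j}P_{t-t_j}f$ with \eqref{eq:chen} and \eqref{eq:apriori}, we obtain
\[
R^n_{s,t}f=R^n_{s,t_1}P_{t-t_1}f+\sum_{j\ge1}\sum_{k<n}R^k_{s,t_j}\big(R^{n-k}_{t_j,t_{j+1}}P_{t-t_{j+1}}f\big).
\]
Subtract these identities for $V$ and $W$. For the first term we use the $L^\infty$ bound in \eqref{eq:RP}. In the other terms we use the $L^q$ bound for the bracket, and induction on $n$ for $R^k_{s,t_j}$, noting that $t_j-s\ge(t-s)/2$. The term $(j,k)$ then obeys the claimed bound with an additional factor $2^{-j(n-k)\delta/\alpha}$, which is summable.
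\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
We show by induction on $n\le N$ that for all $p$ and $\kappa$,
\begin{equation}\label{eq:ind}
\sup_\eps\|x_n(V_\eps)\|_{L^p(\Omega)}\lesssim\Theta^\kappa,\qquad\lim_{\eps,\eps'\to0}\|x_n(V_\eps,V_{\eps'})\|_{L^p(\Omega)}=0.
\end{equation}
Here $V_\eps$ and $V_{\eps'}$ may be built from different mollifiers. Assume \eqref{eq:ind} at all levels below $n$.

Fix $I=[s,t]$ and $x$, and let $F(W)$ be a component of $m^n_I(W)(x)$. By stationarity, $\E F(V_\eps)$ does not depend on $x$. The field $-V_\eps(-\,\cdot)$ has the same covariance as $V_\eps$. By the symmetry of $L$, it produces the function $-m^n_I(V_\eps)(-\,\cdot)$. Hence $\E F(V_\eps)=0$.

The derivative of $m^n_I(W)(x)$ in a smooth periodic direction $h$ is
\[
\sum_{k=0}^{n-1}\int_s^tR^k_{s,r}\big(h\cdot\nabla m^{n-1-k}_{r,t}\big)(x)\,dr.
\]
Let $\gamma=-\beta-d/q>0$, so that $\alpha-d/q+(n-1)\delta=1+n\delta+\gamma$. By Lemma~\ref{lem:Lq} and duality, the derivative of $F$ has the form $\int_{\T^d_\Theta}G(W)\cdot h$, where, with $q'$ conjugate to $q$,
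\begin{align*}
\|G(W)\|_{q'}&\lesssim\ell_I^{1+n\delta+\gamma}(1+Y_{n-1}(W,0)),\\
\|G(W)-G(\tilde W)\|_{q'}&\lesssim\ell_I^{1+n\delta+\gamma}\,Y_{n-1}(W,\tilde W).
\end{align*}
We now use the Gaussian Poincar\'e inequality $\|F-\E F\|_{L^p}\lesssim_p\|\|DF\|_{\mathscr H}\|_{L^p}$, $p\ge2$, where $D$ is the Malliavin derivative \cite[Section~1.5]{Nua}. With $\check\eta_\eps=\eta_\eps(-\,\cdot)$ it gives
\begin{align*}
\|F(V_\eps)\|_{L^p(\Omega)}&\lesssim\Theta^\kappa\ell_I^{1+n\delta+\gamma},\\
\|F(V_\eps)-F(V_{\eps'})\|_{L^p(\Omega)}&\lesssim\|\check\eta_\eps*G(V_\eps)-\check\eta_{\eps'}*G(V_{\eps'})\|_{L^p(\Omega;L^{q'})}.
\end{align*}
By the induction hypothesis, $G(V_\eps)$ converges in $L^p(\Omega;L^{q'})$. Since $q'<\infty$, the last expression tends to zero.

Choose a periodic $\theta$-grid with $\lesssim\Theta^d\ell_I^{-d}$ points of $\Gamma_I$ per period, and bound the supremum in $H_n^p$ by a sum. Then
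\[
\E[H_n(V_\eps,0)^p]\lesssim\Theta^{d+p\kappa}\sum_{j\ge0}2^{j(1+d/\alpha-p\gamma/\alpha)},
\]
and the series converges for large $p$. Dominated convergence in the same sum gives $\E[H_n(V_\eps,V_{\eps'})^p]\to0$. As $p$ is arbitrarily large and $\kappa$ arbitrarily small, \eqref{eq:ext2} yields \eqref{eq:ind}.

This proves the convergence and \eqref{eq:growth}. The $j$-th Littlewood--Paley block of $V$ has pointwise variance $\lesssim2^{2jd/q}$, so $V\in\calC^\beta$ almost surely. Since $m^1$ is linear, the limit is an enhancement of $V$.
\end{proof}

\section{The Brox diffusion with L\'evy noise}\label{s:brox}

Now let $d=1$ and $\mathscr L=(-\Delta)^{\alpha/2}$. Let $\xi$ be a white noise on $\R$ with $\E[\xi(g)^2]=\sigma^2\|g\|_{L^2}^2$, $\sigma>0$, independent of $L$. The field $\xi_\eps=\eta_\eps*\xi$ is smooth and grows sublinearly, so
\[
dX^\eps_t=\xi_\eps(X^\eps_t)dt+dL_t,\qquad X^\eps_0=x,
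\]
has a unique strong solution. We write $\p^\eps_x$ for its law on $D([0,T],\R)$ given $\xi$.

\begin{theorem}\label{thm:brox}
Let $\sigma>0$ and $x\in\R$.
\begin{enumerate}
\item[(i)] If $\alpha\in(3/2,2]$, then as $\eps\to0$ the measures $\p_x^\eps$ converge weakly, in probability, to a limit $\p_x$ that does not depend on $\eta$. Almost surely, $(\p_y)_{y\in\R}$ is a strong Markov family and $\p_x$ is not the law of $x+L$.
\item[(ii)] If $\alpha\in(1,3/2]$, then $\sup_{t\le T}|X_t^\eps-x-L_t|\to0$ in probability.
\end{enumerate}
\end{theorem}

For $\Theta\in\{4,8,16,\dots\}$ let $\xi^\Theta$ be the periodic extension of the restriction of $\xi$ to $[-\Theta/2,\Theta/2]$. Let $X^{\eps,\Theta}$ be the solution with drift $\xi^\Theta_\eps$ and $\p^{\eps,\Theta}_x$ its quenched law. This process agrees with $X^\eps$ until it leaves $[-\Theta/2+1,\Theta/2-1]$.

\subsection{The subcritical case}

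\begin{proof}[Proof of Theorem~\ref{thm:brox}(i)]
Choose $\beta\in(1-\alpha,-1/2)$ so close to $-1/2$ that $2\delta>\alpha-3/2$. By Theorems~\ref{thm:gauss} and \ref{thm:main}, $\p_x^{\eps,\Theta}$ converges in probability to the solution $\p^\Theta_x$ of the martingale problem for the enhancement of $\xi^\Theta$. Lemma~\ref{lem:drift} and Markov's inequality give
\[
\|\p^\eps_x-\p_x^{\eps,\Theta}\|_{TV}+\sup_{\Theta'\ge\Theta}\|\p_x^{\eps,\Theta'}-\p_x^{\eps,\Theta}\|_{TV}\lesssim\Theta^{-1}\big(|x|+(1+\tn{\xi_\eps^\Theta})^{\alpha/\delta}\big).
\]
By \eqref{eq:growth}, the right hand side has expectation $\lesssim(1+|x|)\Theta^{-1/2}$, uniformly in $\eps$. The bound for the second term persists at $\eps=0$, by lower semicontinuity. So almost surely $\p^\Theta_x$ converges in total variation as $\Theta\to\infty$, locally uniformly in $x$. By the bound for the first term, the limit $\p_x$ is also the limit of $\p_x^\eps$. The Markov property and the continuity of the transition kernels in $x$ pass to the limit, and together they give the strong Markov property.

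It remains to show that the drift survives. Fix $\Theta>2|x|+6$ and $f\in C_b^\infty$ with $f'=1$ on $[x-2,x+2]$, and write $X^{\eps,\Theta}=x+Z+L$. We pass to a subsequence along which the enhancements and the laws converge almost surely. The constants below may depend on $\xi$, but not on $\eps$. For small $t$, the event $E$ that $|Z|$ or $|L|$ exceeds one before time $t$ has probability $O(t)$, and $\|Z_t\|_{L^2}=O(t^{1/2})$. Outside $E$ we have $f(X^\eps_t)-f(x+L_t)=Z_t$. Taking quenched expectations, using \eqref{eq:m} and sending $\eps\to0$, we get
\[
\E_{\p_x}[f(X_t)]-P_tf(x)=\int_0^tP_r\xi^\Theta(x)dr+O\big(t+t^{(1+2\delta)/\alpha}\big).
\]
The integral is Gaussian with standard deviation $\simeq t^{1-1/(2\alpha)}$. By our choice of $\delta$, the error is almost surely of smaller order. So the probability that the left hand side vanishes for all $t$ is zero.
\end{proof}

\subsection{The critical and supercritical case}

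From now on $b=\alpha-1\in(0,1/2]$. By the localization above, it suffices to prove (ii) for $X^{\eps,\Theta}$ with $\Theta$ fixed. Rescaling the period to one only changes $\sigma$, $T$, $x$ and $\eps$. So we work on $\T=\R/\mathbb Z$, and we write $\av f=\int_\T f$. Let
\[
\K f(x)=c_b\int_\R\sgn(y)|y|^{-\alpha}\big(f(x+y)-f(x)\big)dy
\]
be the antisymmetric operator with $\K e^{ikx}=i\sgn(k)|k|^be^{ikx}$. For $V\in C^\infty(\T)$, the generator of \eqref{eq:sde} is $\G_Vf=(\K+V)f'$.

On $\T$ the jump kernel is bounded below by some $c>0$. Hence
\begin{equation}\label{eq:doeblin}
\G_Vf=\G_V^\circ f+c(\av f-f)
\end{equation}
for another Markov generator $\G^\circ_V$. By Doeblin's argument there is an invariant probability measure $\rho=\rho(V)$, and every invariant signed measure is a multiple of it. Invariance means that $V\rho-\K\rho$ is constant, so $\rho$ is smooth by bootstrapping. We set $\psi=\rho(-V)$ and $J=\av{V\rho}$. Then
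\begin{equation}\label{eq:cell}
V\rho-\K\rho=J,\qquad V\psi+\K\psi=J,\qquad\rho,\psi\ge0,\qquad\av\rho=\av\psi=1.
\end{equation}
The two constants agree, as one sees by pairing the first equation with $\psi$. In particular $J(-V)=-J(V)$. The number $J$ is the effective velocity, and $\psi$ is the derivative of the corrected coordinate. The next lemma says what we have to prove about them.

\begin{lemma}\label{lem:homog}
Let $V_n\in C^\infty(\T)$ be such that $J_n\to0$, and $\rho_n\to1$ and $\psi_n\to1$ weakly as measures. Then the solutions of \eqref{eq:sde} satisfy $\sup_{t\le T}|X^n_t-x-L_t|\to0$ in probability.
\end{lemma}

\begin{proof}
We omit $n$. Let $\pi$ be periodic with $\pi'=\psi-1$ and $\av\pi=0$. Then $\|\pi\|_\infty\to0$ and $\G_V\pi=J-V$. By It\^o's formula,
\[
X_t-X_0-L_t=Jt-\pi(X_t)+\pi(X_0)+\mathscr N_t
\]
with a martingale $\mathscr N$. If $X_0$ has law $\rho$ modulo one, then \eqref{eq:cell} gives
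\[
\E[\mathscr N_T^2]=T\av{\rho\,(\G_V(\pi^2)-2\pi\G_V\pi)}=-2T\big(\av{\rho\K\pi}+J\av{\rho\pi}\big).
\]
Now $\K\pi=C\int_0^\infty t^{-(1+b)/2}(e^{t\Delta}\psi-1)dt$ with $C>0$. Since $\psi\ge0$, the integral over $t<t_0$ is at least $-C't_0^{(1-b)/2}$. The integral over $t>t_0$ tends to zero uniformly. So $\liminf\av{\rho\K\pi}\ge0$ and $\E[\mathscr N_T^2]\to0$. By Doob's inequality, $\sup_t|X_t-X_0-L_t|\to0$ in probability for this initial law.

Let $\gamma\in(0,1/2)$. The $\rho$-masses of $[x-\gamma,x]$ and $[x,x+\gamma]$ tend to $\gamma$. So each of these intervals contains deterministic starting points, depending on $n$, for which the same convergence holds. Solutions driven by the same $L$ stay ordered, and $\gamma$ is arbitrary.
\end{proof}

The response of $J$ and $\rho$ to a change of the drift is governed by the product $\rho\psi$.

\begin{lemma}\label{lem:response}
The maps $V\mapsto J$ and $V\mapsto\rho\in L^2$ are smooth for the uniform norm. For $f,h\in C^\infty(\T)$ their derivatives in direction $h$ satisfy, uniformly in $V$,
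\[
\partial_hJ=\av{h\rho\psi},\qquad|\partial_h\av{f\rho}|\lesssim\|f'\|_\infty\av{|h|\rho\psi}.
\]
\end{lemma}

\begin{proof}
Let $\Pi g=g-\av g$. Then $(1-\K^{-1}\Pi V)\rho=1$. The operator $\K^{-1}\Pi V$ is compact on $L^2$. Any fixed point of it is an invariant signed measure of mass zero, so it vanishes. Hence $1-\K^{-1}\Pi V$ is invertible, which gives the smoothness. Differentiating \eqref{eq:cell} yields
\[
h\rho+(V-\K)\partial_h\rho=\partial_hJ,\qquad\av{\partial_h\rho}=0.
\]
Pairing with $\psi$ proves the first claim. By the invertibility for $-V$, there is a smooth $g$ with $\av g=0$ such that $(V+\K)g+f$ is constant. Pairing with $g$ gives $\partial_h\av{f\rho}=\av{h\rho g}$. Now $\G_{-V}^*g=-f'$ and $\G_{-V}^*\psi=0$. By \eqref{eq:doeblin} this means
\[
(c-\G^\circ_{-V})^*g=f',\qquad(c-\G^\circ_{-V})^*\psi=c.
\]
The resolvent of $\G^\circ_{-V}$ preserves positivity, so $|g|\le c^{-1}\|f'\|_\infty\psi$.
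\end{proof}

For large $V$, both $\rho$ and $\psi$ can be close to atomic measures. Their product is much better behaved.

\begin{proposition}\label{prop:mobility}
Let $\alpha\in(1,3/2]$. Uniformly in $V\in C^\infty(\T)$ and $z>0$,
\[
\|\rho\psi\|_{L^2(\T)}\lesssim1+J^2,\qquad\int_{-z}^z\av{\rho\,\psi(\cdot+y)}dy\lesssim z(1+J^2).
\]
\end{proposition}

\begin{proof}
We extend $f\in C^\infty(\T)$ to $(x,z)\in\T\times(0,\infty)$ as in Caffarelli and Silvestre \cite{CS}, by convolution with the probability density $Cz^\alpha(x^2+z^2)^{-(1+\alpha)/2}$. This is the Fourier multiplier $\vartheta(|k|z)$, where $\vartheta(0)=1$, $(z^{-b}\vartheta')'=z^{-b}\vartheta$, the functions $\vartheta,\vartheta'$ decay exponentially, and $z^{-b}\vartheta'(z)\to-c_0<0$ as $z\to0$. Define the conjugate $f^\sharp$ by the multiplier $-i\sgn(k)z^{-b}\vartheta'(|k|z)$. Then
\[
\partial_xf^\sharp=z^{-b}\partial_zf,\qquad\partial_zf^\sharp=-z^{-b}\partial_xf,\qquad f^\sharp|_{z=0}=c_0\K f.
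\]
Let $\chi=\psi^\sharp-c_0J$ and $\tilde\chi=\rho^\sharp+c_0J$. By \eqref{eq:cell}, their boundary values are $-c_0V\psi$ and $c_0V\rho$. We set
\[
A=\rho\psi-z^{2b}\chi\tilde\chi,\qquad B=\psi\tilde\chi+\rho\chi,\qquad S=-2z^{2b}\chi\tilde\chi.
\]
The product rule gives a system in which $V$ no longer appears:
\begin{equation}\label{eq:system}
\partial_xA=-z^b\partial_zB,\qquad\partial_zA=z^b\partial_xB+\frac bzS,\qquad B|_{z=0}=0.
\end{equation}
We also have the algebraic inequality
\[
2AS=S^2+z^{2b}\big((\rho\chi-\psi\tilde\chi)^2-B^2\big)\ge S^2-z^{2b}B^2.
\]
Using \eqref{eq:system} and integrating by parts in $x$, we obtain
\begin{equation}\label{eq:mono}
\frac d{dz}\av{A^2-z^{2b}B^2}=\frac{2b}z\av{AS-z^{2b}B^2}\ge\frac bz\av{S^2-3z^{2b}B^2}.
\end{equation}

Next we control $B$ by $S$. By \eqref{eq:system} we have $\av B=0$, and for $k\ne0$ the Fourier coefficients satisfy
\[
-(z^b\hat B_k')'+k^2z^b\hat B_k=\frac{kb}z\,i\hat S_k.
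\]
Near $z=0$ we have $\partial_zB=O(z^{-b})$, $B=O(z^{1-b})$ and $S=O(z^{2b})$, with constants depending on $V$. The Fourier coefficients of $\rho$ and $\psi$ are bounded by one. So for $z\ge1$ the functions $\rho-1,\psi-1,\rho^\sharp,\psi^\sharp$ and their derivatives are $O(e^{-z})$, uniformly in $V$. We apply Lemma~\ref{lem:hardy} to the real and imaginary part of each mode and obtain
\[
\int_0^\infty\av{z^{2b}B^2}\frac{dz}z\le b^2\int_0^\infty\av{(S-\av S)^2}\frac{dz}z\le\frac14\int_0^1\av{S^2}\frac{dz}z+C(1+J^2)^2.
\]
Integrating \eqref{eq:mono} over $(0,1)$ and using $|A(\cdot,1)|\lesssim1+J^2$, we conclude that
\[
\av{A^2}|_{z=0}+\frac b4\int_0^1\av{S^2}\frac{dz}z\lesssim(1+J^2)^2.
\]
Since $A=\rho\psi$ at $z=0$, this is the first claim.

It also follows that $\int_0^1\av{z^{2b}B^2}\frac{dz}z\lesssim(1+J^2)^2$. Then \eqref{eq:mono} gives $\av{A^2-z^{2b}B^2}\lesssim(1+J^2)^2$ for all $z\le1$. The extensions satisfy $\rho\psi=A-S/2$, and therefore
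\[
\int_z^{2z}\av{\rho(\cdot,z')\psi(\cdot,z')}\frac{dz'}{z'}\lesssim1+J^2,\qquad z\le1/2.
\]
For $z'\in[z,2z]$, the convolution of the extension kernel with itself is $\gtrsim z^{-1}\mathbf 1_{[-z,z]}$. This proves the second claim for $z\le1/2$. For larger $z$ it follows from $\av\rho=\av\psi=1$.
\end{proof}

Now let $V=\eta_\eps*\xi$, where $\xi$ is a white noise of intensity $\sigma$ on $\T$, and let $\mathsf M_\eps=\rho\psi/(1+J^2)$. By stationarity and Proposition~\ref{prop:mobility}, $\E[\mathsf M_\eps(y)^2]\lesssim1$ uniformly in $\eps$ and $y$.

\begin{proposition}\label{prop:vanish}
If $\alpha\in(1,3/2]$, then $\E[\mathsf M_\eps(0)]\to0$ as $\eps\to0$.
\end{proposition}

The idea is the following. If $\rho\psi$ stayed positive, then resampling the noise at a small scale $r$ would bend the primitive of $\psi$ at that scale. But a monotone function is differentiable almost everywhere.

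\begin{proof}
By the $L^2$ bound it suffices to prove convergence in probability. For $c\in(0,1)$ let $a(y)$ be the indicator of $\{\rho(y)\ge c,\ \psi(y)\ge c,\ |J|\le1/c\}$. Since $\rho(0)$ and $\psi(0)$ have mean one, it is enough to show $\E[a(0)]\to0$ for every $c$. Suppose instead that $\E[a(0)]\ge p>0$ along a sequence $\eps\to0$. We may assume that along this sequence $\psi(y)dy$ converges in law to a stationary random probability measure $\Psi$ on $\T$.

We will choose small parameters $\tau$, $r_0$, $r$, $\eps$, in this order, with $\tau,r_0<1/2$ and $\eps<r<r_0/50$. The constants $c_i$ and $C$ do not depend on them.

\textit{Step 1: Resampling.} Let $e=(4r)^{-1/2}\mathbf 1_{[-2r,2r]}\in L^2(\T)$. Obtain $\bar\xi$ from $\xi$ by resampling the coefficient $\xi(e)$, and mark all objects built from $\bar\xi$ with a bar. Then $\bar V-V=\zeta\,\eta_\eps*e$, where $\zeta$ is centered Gaussian with variance $2\sigma^2$. The two noises are conditionally independent and identically distributed given $\xi-\xi(e)e$. So $\E[a(y)\bar a(y)]\ge p^2$ by Jensen's inequality. Hence $U=\frac1{2r}\int_{-r}^ra\bar a$ is at least $p^2/2$ with probability at least $p^2/2$. Exchanging the noises preserves $U$ and changes the sign of $\zeta$. Therefore, for small $c_1>0$, the event
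\[
E=\{U\ge p^2/2,\ \zeta\ge c_1\}
\]
has probability at least $p^2/8$. Let $\mu,\bar\mu$ be the averages of $\psi,\bar\psi$ over $[-r,r]$. On $E$ we have
\begin{equation}\label{eq:onE}
|J|,|\bar J|\le1/c,\qquad\mu,\bar\mu\ge c_2,\qquad\bar V\ge V,\qquad\int_{-r}^r(\bar V-V)\bar\rho\psi\ge c_3r^{1/2}.
\end{equation}

\textit{Step 2: Flatness.} By stationarity and Lebesgue's theorem, the distribution function $F$ of $\Psi$, normalized by $F(0)=0$, almost surely has a finite derivative $D$ at $0$. Let $\tau'=c_2\tau/6$. Choose $r_0$ so that $|F(y)-Dy|\le\tau'|y|$ for all $|y|\le2r_0$, with probability at least $1-p^2/200$. Fix $r$. By Skorokhod's representation theorem and monotonicity, for small $\eps$ we have with probability at least $1-p^2/100$
\[
\Big|\int_0^y\psi-Dy\Big|\le2\tau'(r+|y|),\qquad|y|\le r_0.
\]
This implies $|\mu-D|\le4\tau'$, and hence $|\int_0^y\psi-\mu y|\le c_2\tau(r+|y|)$. The last event depends only on $\psi$, and $\bar\psi$ has the same law. On $E$ we set $\varphi(y)=\mu^{-1}\int_0^y\psi$ and $\bar\varphi(y)=\bar\mu^{-1}\int_0^y\bar\psi$. Then on a subset of $E$ of probability at least $p^2/10$,
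\begin{equation}\label{eq:flat}
|\varphi(y)-y|\vee|\bar\varphi(y)-y|\le\tau(r+|y|),\qquad|y|\le r_0.
\end{equation}

\textit{Step 3: A barrier.} Let $\kappa$ be smooth, odd and non-decreasing with $\kappa=1$ on $[1,\infty)$. Set $\kappa_r=\kappa(\cdot/r)$ and $\Phi(y)=\bar\mu^{-1}\int_0^y\kappa_r\bar\psi$. We let $\G=\G_{\bar V}$ act on functions on $\R$. By \eqref{eq:cell},
\[
\bar\mu\,\G\Phi=[\K,\kappa_r]\bar\psi+\kappa_r\bar J,\qquad|[\K,\kappa_r]\bar\psi(x)|\lesssim\int_\R|y|^{-\alpha}\Big(1\wedge\frac{|y|}r\Big)\bar\psi(x+y)dy.
\]
We use stationarity, split the $y$-integral dyadically and apply the second bound of Proposition~\ref{prop:mobility}. This gives
\[
\E\Big[\frac1{1+\bar J^2}\int_{-24r}^{24r}\bar\rho\,|[\K,\kappa_r]\bar\psi|\Big]\lesssim r^{2-\alpha}\le r^{1/2},
\]
where the last step uses $\alpha\le3/2$. Moreover, $\E[\mu]=\E[\bar\rho(y)]=1$. By Markov's inequality there is a realization for which \eqref{eq:onE} and \eqref{eq:flat} hold, and also
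\begin{equation}\label{eq:markov}
\mu\le C,\qquad\int_{-24r}^{24r}\bar\rho\le Cr,\qquad\int_{-24r}^{24r}\bar\rho\,|\G\Phi|\le Cr^{1/2}.
\end{equation}

\textit{Step 4: The contradiction.} Fix such a realization and set
\[
v=\varphi-\bar\varphi+2\tau(11r-4\Phi),\qquad O=\{v>0\}\cap[-r_0,r_0].
\]
We have $0\le\Phi\le2r$ on $[-r,r]$, and $\Phi(y)\ge|\bar\varphi(y)|-2r\ge|y|/2-3r$ on $[-r_0,r_0]$. By \eqref{eq:flat}, $v\ge2\tau r$ on $[-r,r]$ and $v(y)\le2\tau(24r-|y|)$ on $[-r_0,r_0]$. Thus $[-r,r]\subset O\subset[-24r,24r]$. On all of $\R$ we have $|v(y)|\le C(1+|y|)$.

Let $g$ be smooth and convex, with $g=0$ on $(-\infty,0]$ and $g'\le1$. Then $v_0=g(v)\mathbf 1_{[-r_0,r_0]}$ lies in $C_c^\infty(\R)$, so $\int_\R\bar\rho\,\G v_0=0$ by invariance. Outside $O$ the function $v_0$ takes its minimum, so $\G v_0\ge0$ there. On $O$, convexity and the growth bound for $v$ give
\[
\G v_0\ge\G(g(v))-C(r_0)\ge g'(v)\G v-C(r_0).
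\]
Letting $g'\uparrow\mathbf 1_{(0,\infty)}$, we get $\int_O\bar\rho\,\G v\le C(r_0)\int_O\bar\rho$. But by \eqref{eq:cell},
\[
\G v=\frac{(\bar V-V)\psi}\mu+\frac J\mu-\frac{\bar J}{\bar\mu}-8\tau\G\Phi.
\]
So \eqref{eq:onE} and \eqref{eq:markov} give $c_4r^{1/2}\le C\tau r^{1/2}+C(r_0)r$. This is false if we first take $\tau$ small and then $r$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brox}(ii)]
Let $F$ be either $\arctan J$ or $\av{f\rho}/(1+J^2)$, where $f\in C^\infty(\T)$ and $\av f=0$. Then $\E[F]=0$. In the first case this follows from $J(-V)=-J(V)$, and in the second from stationarity. By Lemma~\ref{lem:response}, $|D_yF|\lesssim\check\eta_\eps*\mathsf M_\eps(y)$. So, uniformly in $y$, the variable $D_yF$ is bounded in $L^2(\Omega)$, and by Proposition~\ref{prop:vanish} it tends to zero in $L^p(\Omega)$ for every $p<2$.

We conclude as in the proof of Talagrand's $L^1$--$L^2$ inequality \cite{Tal,CL}. Let $(T_t)$ be the Ornstein--Uhlenbeck semigroup. The chaos expansion and Nelson's hypercontractivity \cite[Section~1.4]{Nua} give
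\[
\E[F^2]=2\int_0^\infty\!\!\int_\T e^{-2t}\|T_tD_yF\|_{L^2(\Omega)}^2dy\,dt\le2\int_0^\infty e^{-2t}\sup_y\|D_yF\|^2_{L^{1+e^{-2t}}(\Omega)}dt.
\]
The right hand side tends to zero by dominated convergence. Hence $J\to0$ and $\rho\to1$ weakly, in probability. The same holds for $\psi$, which has the same law as $\rho$. Along subsequences the convergence is almost sure, and Lemma~\ref{lem:homog} completes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Comparison with the paracontrolled enhancement}\label{a:comp}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
We use the paraproduct and Schauder estimates of \cite[Section~2]{KP}. In particular, $\|P_hf\|_{\calC^{\gamma+\vartheta}}\lesssim h^{-\vartheta/\alpha}\|f\|_{\calC^\gamma}$ for $\vartheta\ge0$, and $\|P_hf\|_\infty\lesssim h^{\gamma/\alpha}\|f\|_{\calC^\gamma}$ for $\gamma<0$. Let $\delta'=\alpha+\beta'-1<\delta$. With constants linear in $\|V\|_{C_T\calC^\beta}$,
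\[
\|m^1_I\|_\infty\lesssim\ell_I^{1+\delta},\qquad\|\nabla m^1_I\|_\infty\lesssim\ell_I^\delta,\qquad\|\nabla m_I^1\|_{\calC^{\delta'}}\lesssim1.
\]
If $\beta>(1-\alpha)/2$, then $\mathscr X^\beta=C_T\calC^\beta$ and $N=1$, so we are done.

Otherwise $N=2$ and $\beta+\delta\le0$. Convergence in $\mathscr X^\beta$ then includes the convergence of the resonant product $r\mapsto V_r\odot\nabla m^1_{r,T}$ in $C_T\calC^{\beta+\delta}$. We decompose the product in $m^2_{s,t}=\int_s^tP_{r-s}(V_r\cdot\nabla m^1_{r,t})dr$, writing $\ell=(t-s)^{1/\alpha}$. The paraproduct with $\nabla m^1_{r,t}$ at low frequency is $O(\ell^\delta)$ in $\calC^\beta$. The other paraproduct is $O(1)$ in $\calC^{\beta+\delta'}$. The resonant product equals
\[
V_r\odot\nabla m^1_{r,T}-V_r\odot P_{t-r}\nabla m^1_{t,T}.
\]
Its first term is $O(1)$ in $\calC^{\beta+\delta'}$. Its second term is bounded in $L^\infty$ by a multiple of
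\[
\|P_{t-r}\nabla m^1_{t,T}\|_{\calC^{-\beta+\delta-\delta'}}\lesssim(t-r)^{(\beta+2\delta'-\delta)/\alpha}.
\]
Integrating in $r$ and using $\alpha+\beta=1+\delta$, we get $\|m^2_{s,t}\|_\infty\lesssim\ell^{1+2\delta'}$. Every term is linear or bilinear in the data, so the same estimates apply to differences.
\end{proof}

\subsection{A weighted inequality}

\begin{lemma}\label{lem:hardy}
Let $b\in(0,1/2]$ and $k\ne0$. Let $B\in C^2(0,\infty)$ be real, with $B=O(z^{1-b})$ and $B'=O(z^{-b})$ at zero, and with $B,B'$ decaying exponentially at infinity. If $-(z^bB')'+k^2z^bB=kbS/z$, then
\[
\int_0^\infty z^{2b}B^2\frac{dz}z\le b^2\int_0^\infty S^2\frac{dz}z.
\]
\end{lemma}

\begin{proof}
By scaling we may take $k=1$. Write $I_p=\int z^pB^2$, $E_0=I_b$, $E_1=\int z^b(B')^2$ and $\|S\|^2=\int S^2\frac{dz}z$. Testing the equation with $B$ gives
\begin{equation}\label{eq:energy}
4E_0E_1\le(E_0+E_1)^2\le b^2\|S\|^2I_{-1}.
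\end{equation}
Let $H=\frac{(1-b)^2}4I_{b-2}$. For $\lambda\in\R$, integration by parts gives
\[
0\le\int z^b\Big(B'-\frac{1-b}{2z}B+\lambda B\Big)^2=E_1-H-\lambda I_{b-1}+\lambda^2E_0.
\]
Hence $H\le E_1$ and $I_{b-1}^2\le4E_0(E_1-H)$. By H\"older's inequality, $I_{-1}\le I_{b-2}^bI_{b-1}^{1-b}$ and $I_{2b-1}\le E_0^bI_{b-1}^{1-b}$. Since $H^b(E_1-H)^{1-b}\le b^b(1-b)^{1-b}E_1$, we obtain
\[
I_{-1}I_{2b-1}\le\frac{4E_0H^b(E_1-H)^{1-b}}{(1-b)^{2b}}\le\Big(\frac b{1-b}\Big)^b(1-b)^{1-2b}\,4E_0E_1\le4E_0E_1,
\]
where the last step uses $b\le1/2$. Together with \eqref{eq:energy} this yields $I_{2b-1}\le b^2\|S\|^2$.
\end{proof}

\end{document}
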